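\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\G}{{\mathbb G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Curves with prescribed $p$-torsion in the expected dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an algebraically closed field of any characteristic $p>0$ and a symmetric ${\rm BT}_1$ group scheme of rank $p^{2g}$ and $p$-rank $f$, whose stratum in $\A_g$ has codimension $c$. We prove that if $c\le 3g-81(g-f)$, then this group scheme is the $p$-torsion of the Jacobian of a smooth curve, and the locus of such curves has a component of the expected dimension $3g-3-c$. The same conclusion holds for all $2^{g-f-1}$ group schemes of $p$-rank $f<g$ when $g-f\le\sqrt{6g}-16$. This range is optimal up to the additive constant. The proofs smooth stable curves in which almost every node solves three of the equations of the stratum.
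\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. The moduli space $\A_g$ of principally polarized abelian varieties over $k$ is a union of $2^g$ Ekedahl--Oort strata, one for each isomorphism class of the $p$-torsion group scheme. A dimension count suggests that a stratum of codimension $c\le 3g-3$ should contain a family of dimension $3g-3-c$ of Jacobians of smooth curves. We prove this for curves of large $p$-rank, in a range which is asymptotically as large as possible.

A group scheme of $p$-rank $f=g-r$ has the form $({\mathbb Z}/p\oplus\mu_p)^f\oplus\G$, where the \emph{local-local part} $\G$ has rank $p^{2r}$. For $r\ge1$ there are $2^{r-1}$ choices of $\G$. The codimension $c$ of the stratum depends only on $\G$, and $r\le c\le r(r+1)/2$. Let $\M_g[\G]\subset\M_g$ be the locus of smooth curves $X$ such that $J_X[p]$ has local-local part $\G$. We say that $\G$ \emph{occurs in the expected dimension in genus $g$} if $\M_g[\G]$ has a (non-empty) irreducible component of dimension $3g-3-c$.

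Faber and van der Geer proved that the $p$-rank strata of $\M_g$ have the expected dimension \cite[Thm.\ 2.3]{FG}. Pries \cite{P} treated the finer question when $r\le3$. She obtained families of the expected dimension with $a$-number $1$ for $r=2,3$, and with $a$-number $2$ for $r=2$ and $p\ge5$. She also realized all four group schemes with $r=3$, under conditions on $p$ and $g$. Later work propagates such results from one genus to higher genera \cite[Thm.\ 6.4]{P2}, bounds the dimensions of some strata \cite{D}, and studies special families of curves \cite{EP,GP,Zh}. Pries and Ulmer showed that every ${\rm BT}_1$ group scheme is a direct factor of some $J_X[p]$, with no prescription on the other factor \cite{PU}.

Our results hold for every prime $p$, with constants independent of $p$.

\begin{description}
\item[Theorem \ref{Tmain}:] If $c\le 3g-81r$, then $\G$ occurs in the expected dimension in genus $g$.
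\item[Theorem \ref{Tall}:] If $1\le r\le\sqrt{6g}-16$, then all $2^{r-1}$ choices of $\G$ occur in the expected dimension in genus $g$. This is false if $r\ge\sqrt{6g}$.
\item[Corollary \ref{Calmost}:] Fix $0<\lambda<3$. Among the strata of $\A_g$ of codimension at most $\lambda g$, the proportion which occur in the expected dimension tends to $1$ as $g\to\infty$.
\item[Theorem \ref{Tfa}:] If $2\le a\le\min(g-f,\sqrt{6f}-15)$, then the locus of smooth curves of genus $g$, $p$-rank $f$ and $a$-number $a$ has a component of the expected dimension $2g-3+f-\binom a2$.
\end{description}

Here is the idea of the proof. Near a superspecial point, the $p$-torsion is governed by a symmetric matrix $T$. Adding a node to a stable curve raises the genus by one and adds three moduli, so to reach codimension $3g$ almost every node must solve three equations. We cut $T$ into $3\times3$ blocks and show that three nodes can give a block any sufficiently \emph{general} value. The values that we need are special; most are zero. We therefore add nine rational components, shared by all the blocks, whose second order effect makes each required value general. Finally, we represent $\G$ by a sparse matrix, so that only $c/9+O(r)$ blocks have to be controlled.

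There are analogous results for other special loci. Benzo constructed components of the expected codimension in loci of complex curves with a large theta characteristic, up to codimension about $2g$ \cite{Be}. Pflueger did so for Brill--Noether loci, up to a multiple of $g$ which tends to $3g$ with the rank \cite{Pf}. We do not use these results.

Section \ref{Sback} contains background, and Section \ref{Ssmooth} contains the smoothing result. The theorems are deduced in Section \ref{Sresults}. Section \ref{Squest} explains what the method does not prove and why some error term is necessary.

\section{Background}\label{Sback}

\subsection{Moduli spaces}

The stacks $\M_g\subset\overline{\M}_g$ and $\A_g$ are taken over $k$, and all deformations are in equal characteristic. We write $\m$ for the maximal ideal of a local ring and $\Sym_n$ for the space of symmetric $n\times n$ matrices. For a matrix $\gamma$, we write $\gamma^t$ for its transpose and $\gamma^{(p)}$ for the matrix of $p$-th powers of its entries.

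The Kodaira--Spencer map identifies the cotangent space of $\A_g$ at $A$ with $S^2H^0(A,\Omega^1)$ \cite[III.9]{FC}. At a smooth curve $X$, the codifferential of the Torelli map is the multiplication map $S^2H^0(X,\Omega^1)\to H^0(X,(\Omega^1)^{\otimes2})$ \cite{OS}.

\subsection{Group schemes}\label{Sgroup}

A \emph{polarized module} over a local $k$-algebra consists of a free module $H$ of rank $2n$, a perfect alternating pairing, Lagrangian summands $E$ and $D$, and a $p$-linear map $F:H\to H$ which induces an isomorphism $(H/E)^{(p)}\to D$. An example is $H^1_{dR}(A)$ for a principally polarized abelian scheme $A$, with $E$ the Hodge filtration. Over an algebraically closed field, let $V$ be the adjoint of $F$. Then polarized modules are the Dieudonn\'e modules of symmetric ${\rm BT}_1$ group schemes, and $H^1_{dR}(A)$ is that of $A[p]$. The $a$-number is the dimension of $E\cap D$, which is the kernel of the Cartier operator on $H^0(A,\Omega^1)$.

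We use the following results of Oort \cite[Thm.\ 1.2 and \S\S2, 5, 9]{O}, over an algebraically closed field.
\begin{description}
\item[(O1)] The subspaces obtained from $H$ by repeatedly applying $F$ and $\perp$ form a chain, the \emph{canonical filtration}. Refine it to a self-dual complete flag $(N_i)$ and put $\nu_i=\dim FN_i$. Between two consecutive canonical indices, either $\nu_i$ or $i-\nu_i$ is constant. The type $[\nu_1,\ldots,\nu_n]$ determines the group scheme. The $p$-rank is $\max\{i\mid\nu_i=i\}$ and the $a$-number is $n-\nu_n$.
\item[(O2)] There is a symplectic basis $X_1,Y_1,\ldots,X_n,Y_n$ of $H$ such that $FY_i=0$ and each $FX_i$ is a member of the basis.
\item[(O3)] The stratum of $\A_n$ of a given type has pure codimension $c=\sum_{i=1}^n(i-\nu_i)$.
\end{description}
Let $I_1$ be the $p$-torsion of a supersingular elliptic curve. Then $I_1^r$ is the only local-local part with rank $p^{2r}$ and $a$-number $r$, and it has $c=r(r+1)/2$. Throughout, $\G$ denotes a local-local part, with invariants $r\ge1$ and $c$.

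Suppose that $U\subset D$ is an $F$-stable summand on which the linearization of $F$ is bijective. Then $U^\perp/U$ is again a polarized module. At each geometric point it has the same local-local part as $H$, because $F$ is bijective on $U$ and $V$ is bijective on $H/U^\perp$. We call it the \emph{reduction} of $H$ by $U$. Reduction does not change $H/(E+D)$.

\subsection{The boundary of $\M_g$}\label{Sboundary}

Let $X_0$ be a stable curve with smooth components. Its universal deformation $X/R$ can be constructed by plumbing. Take the universal deformation of the pointed normalization and choose formal coordinates along the marked sections. At each node $e$, glue the two coordinates by $xy=q_e$. Then $R$ is a power series ring in the $q_e$ and the moduli of the pointed components.

We recall the properties of the Raynaud extension \cite[Ch.\ II]{FC}, \cite[7.3, 9.2, 9.4]{BLR}. The semi-abelian scheme $J={\rm Pic}^0_{X/R}$ has the same formal completion as an extension $\tilde J$ of a principally polarized abelian scheme $A/R$ by a torus. The closed fibre $A_0$ is the product of the Jacobians of the components of $X_0$. The formation of $A$ commutes with passing to quotients of $R$. Where $q_e=0$, it is unchanged by normalizing the node $e$. For a family of compact type, $A$ is the Jacobian.

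The group scheme $\tilde J[p]$ is the finite part of $J[p]$, which is open and closed. This has two consequences. First, at every geometric point $s$ where $X_s$ is smooth, $J_{X_s}[p]$ and $A_s[p]$ have the same local-local part. Second, the linearized Frobenius maps of $H^1(X,\OO)={\rm Lie}\,J$ and $H^1(A,\OO)\cong{\rm Lie}\,A$ have the same cokernel, since the $p$-operation on the Lie algebra of a torus has bijective linearization.

\section{Local Model and Smoothing Result}\label{Ssmooth}

\subsection{Description of group schemes by symmetric matrices}

For $T$ symmetric and $\Pi$ invertible, both of size $n$, let $H(T,\Pi)$ be the polarized module of pairs $(x,y)$ of column vectors with
\[
\langle(x,y),(x',y')\rangle=x^ty'-y^tx',\qquad F(x,y)=\bigl(\Pi(y-Tx)^{(p)},0\bigr).
\]
Here $E$ is the graph of $T$, and $D=\{y=0\}$. Put $H(T)=H(T,I)$. The substitution $(x,y)\mapsto((\gamma^t)^{-1}x,\gamma y)$ gives
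\begin{equation}\label{Echange}
H(T,\gamma^t\Pi\gamma^{(p)})\cong H(\gamma T\gamma^t,\Pi).
\end{equation}
By Lang's theorem, the map $\gamma\mapsto\gamma^t\gamma^{(p)}$ on ${\rm GL}_n$ is surjective and \'etale.

Let $Z_n(\G)\subset\Sym_n$ be the set of $T$ such that $H(T)$ has local-local part $\G$. By \eqref{Echange}, it is stable under permutations of the coordinates. It is also a cone. Indeed, $(x,y)\mapsto(\lambda^px,\lambda y)$ is a bijection $H(T)\to H(\lambda^{1-p}T)$ which respects $F$ and $\perp$, and hence the type.

The first lemma is a mod $p$ form of the description of deformations by displays \cite{NO}.

\begin{lemma}\label{Lmatrix}
Let $A/R$ be the universal deformation of a principally polarized abelian variety $A_0$ with $a$-number $n$. Let $K$ be the kernel of the Cartier operator of $A_0$. There are a basis $\omega_1,\ldots,\omega_n$ of $K$ and a symmetric $n\times n$ matrix $T$ with entries in $\m$ such that:
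\begin{description}
\item[(1)] the linearized Frobenius map of $H^1(A,\OO)$ has the same cokernel as $T$;
\item[(2)] at the closed point, $dT_{ij}$ is the Kodaira--Spencer image of $\omega_i\omega_j$;
\item[(3)] if $A_0[p]$ has local-local part $I_1^n$, then $A_s[p]$ and $H(T(s))$ have the same local-local part at every geometric point $s$ of $\Spec R$.
\end{description}
If $A_0$ is a product, one can arrange that on the locus of products $T$ is block diagonal, with blocks the matrices chosen for the factors.
\end{lemma}

\begin{proof}
The part of $H^1_{dR}(A_0)$ on which $F$ is bijective has a basis of $F$-fixed vectors. Each has an $F$-fixed lift to $H^1_{dR}(A)$, namely $\lim F^iu$ for any lift $u$. These lifts span a summand $U$. It is stable under the Gauss--Manin connection $\nabla$, since $\nabla$ kills the image of $F$. Let $H$ be the reduction of $H^1_{dR}(A)$ by $U$.

Choosing a Lagrangian complement to both $E$ and $D$ gives $H\cong H(\tilde T,\Pi)$. By \eqref{Echange} we may assume that $\tilde T=T\oplus T'$, where $T'$ is invertible and $T$ has entries in $\m$. Then $K$ is spanned by the first $n$ basis vectors of $D$ at the closed point, and $H/(E+D)={\rm coker}\,T$. This proves (1).

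Since $D$ is stable under $\nabla$, for a tangent vector $v$ at the closed point we have $\nabla_v(x,Tx)\equiv(0,v(T)x)$ modulo $D$. Pairing with $K$ gives (2).

In case (3), there is no block $T'$. Since $R$ is complete, we can write $\Pi=\gamma^t\gamma^{(p)}$ over $R$ and use \eqref{Echange} to make $\Pi=I$.

For the last statement, make all the choices factor by factor on the locus of products and lift them to $R$.
\end{proof}

\begin{lemma}\label{Lsparse}
If $n\ge r$, then $Z_n(\G)$ is non-empty. If $n\ge2r$, then $Z_n(\G)$ contains a matrix with at most $5r$ non-zero entries above the diagonal.
\end{lemma}

\begin{proof}
Replacing $T$ by $T\oplus I$ adds an ordinary summand to $H(T)$. So it suffices to treat $n=r$ and $n=2r$.

Take the basis (O2) of the module of $\G$. Exactly one of $X_i,Y_i$ lies in $D$. Replace the pair $(X_i,Y_i)$ by $(X_i,Y_i-X_i)$ in the first case and by $(Y_i,-X_i)$ in the second. In the new basis the module is $H(\Delta,\Pi)$, where $\Delta$ is diagonal and $\Pi$ is a signed permutation matrix. Lang's theorem and \eqref{Echange} now give the first claim.

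Let the non-zero entries of $\Pi$ be $s_i=\Pi_{i,\pi(i)}$. Put $[v,w]=v^tw^{(p)}$, and write $k^{2r}$ as a sum of coordinate planes $P_1,\ldots,P_r$. By Lang's theorem, $P_i$ has a basis $a_i,b_i$ with
\[
[a_i,a_i]=1,\qquad[a_i,b_i]=s_i,\qquad[b_i,a_i]=0,\qquad[b_i,b_i]=-1.
\]
Define $a_i',b_i'\in P_i$ by $[a_i,a_i']=[b_i,b_i']=1$ and $[a_i,b_i']=[b_i,a_i']=0$. Let $\gamma$ be the matrix with columns
\[
\gamma_i=a_i+b_{\pi^{-1}(i)},\qquad\gamma_{r+i}=a_i'-b'_{\pi^{-1}(i)}\qquad(1\le i\le r).
\]
Then $[\gamma_i,\gamma_j]=\Pi_{ij}$ and $[\gamma_i,\gamma_{r+j}]=0$ for $i,j\le r$. Since $\Pi$ is invertible and the $\gamma_{r+j}$ are independent, $\gamma$ is invertible. Moreover,
\[
\gamma^t\gamma^{(p)}=\begin{pmatrix}\Pi&0\\ *&*\end{pmatrix}.
\]
In $H(\Delta\oplus I,\gamma^t\gamma^{(p)})$, the last $r$ basis vectors of $D$ therefore span an $F$-stable subspace on which $F$ is bijective. The reduction by this subspace is $H(\Delta,\Pi)$. By \eqref{Echange}, the matrix $T_0=\gamma(\Delta\oplus I)\gamma^t$ lies in $Z_{2r}(\G)$.

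The matrix $T_0$ is a linear combination of the $\gamma_j\gamma_j^t$. So it is supported on the $2\times2$ blocks $(i,i)$ and $(i,\pi^{\pm1}(i))$, which have at most $r+4r$ positions above the diagonal.
\end{proof}

Call a set $S$ of pairs $(\alpha,\beta)$ with $1\le\alpha\le\beta\le r$ a \emph{staircase} if, along with $(\alpha,\beta)$, it contains every such pair $(\alpha',\beta')$ with $\alpha'\le\alpha$ and $\beta'\le\beta$. The next lemma is an infinitesimal version of the comparison between Ekedahl--Oort strata and Schubert cells due to Ekedahl and van der Geer \cite{EG}.

\begin{lemma}\label{Ltangent}
For $n\ge r$, the set $Z=Z_n(\G)$ is a smooth locally closed subvariety of pure codimension $c$. Let $T_0\in Z$. After a permutation of the coordinates, there is a staircase $S$ with $c$ elements such that the symmetric matrices supported on $S$ and its transpose form a complement to the tangent space of $Z$ at $T_0$.
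\end{lemma}

\begin{proof}
By (O1), $Z$ is defined by finitely many successive rank conditions. So it is locally closed. With the reduced structure on $Z$, each member $N$ of the canonical filtration is a subbundle, and so is $E\cap N$. Apply Lemma \ref{Lmatrix} to a product of $n$ supersingular elliptic curves. It identifies the completed local ring of $\A_n$ with that of $\Sym_n$ at $0$, compatibly with the types. Each component of the cone $Z$ has $0$ in its closure, so it has codimension $c$ by (O3).

Let $T_0+\epsilon\Theta$ be a $k[\epsilon]/(\epsilon^2)$-point of $Z$. Vectors in the image of $F$ have $p$-th powers as coordinates, so they do not depend on $\epsilon$. Hence no canonical subspace $N$ depends on $\epsilon$. Suppose that $(x,T_0x)\in N$ and $(x',T_0x')\in N^\perp$. Lift the first vector to a section of $E\cap N$ over $k[\epsilon]/(\epsilon^2)$ and pair it with the second. This gives $(x')^t\Theta x=0$.

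Identify $E$ with $k^n$ by the first projection. The flag $(N_i)$ induces a complete flag on $E$; choose an adapted basis $w_1,\ldots,w_n$. For $i\le n$, we have $\dim(E\cap N_i)=i-\nu_i$ and $\dim(E\cap N_i^\perp)=n-\nu_i$. Put
\[
S=\{(\alpha,\beta)\mid1\le\alpha\le\beta,\ \ \alpha\le i-\nu_i\text{ and }\beta\le n-\nu_i\text{ for some }i\le n\}.
\]
This is a staircase, since $i>\nu_i$ implies $\nu_i\ge n-r$. Each $i$ with $\nu_i=\nu_{i-1}$ contributes the row $\alpha=i-\nu_i$, which has $n+1-i$ elements. Thus $\#S=\sum(i-\nu_i)=c$. By (O1), canonical indices $i$ suffice in the definition of $S$. So the tangent space satisfies the $c$ independent equations
\begin{equation}\label{Etangent}
w_\alpha^t\Theta w_\beta=0\qquad((\alpha,\beta)\in S).
\end{equation}
It follows that $Z$ is smooth and that \eqref{Etangent} defines its tangent space.

After a permutation of the coordinates, we can choose the adapted basis so that $w_\alpha$ is the $\alpha$-th coordinate vector plus a combination of later ones. Let $\Theta\ne0$ be supported on $S$ and its transpose. Choose $(\alpha,\beta)\in S$ with $\Theta_{\alpha\beta}\ne0$ and $\alpha+\beta$ maximal. Then $w_\alpha^t\Theta w_\beta=\Theta_{\alpha\beta}\ne0$, so $\Theta$ is not tangent to $Z$.
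\end{proof}

\subsection{The matrix near the boundary}

Let $X/R$ and $A/R$ be as in Section \ref{Sboundary}. We write $T$ also for the pullback to $R$ of the matrix of Lemma \ref{Lmatrix}, chosen compatibly with the decomposition of $A_0$ as a product. The $\omega_i$ are regular forms on the normalization of $X_0$. For a point $P$ of the normalization with coordinate $x$, let $v(P)\in k^n$ be the vector with entries $(\omega_i/dx)(P)$. Put $v\odot w=vw^t+wv^t$. We suppress one universal sign; this is harmless because the sets $Z_n(\G)$ are cones.

Over ${\mathbb C}$, the analogous formulas for period matrices are well known; see \cite{Y,HN}.

\begin{lemma}\label{Lnode}
Let $P$ and $Q$ lie on distinct components of $X_0$.
\begin{description}
\item[(1)] If a node $e$ joins $P$ to $Q$, then the coefficient of $q_e$ in $T$ is $v(P)\odot v(Q)$. The formula remains valid when $P$ and $Q$ move on fixed components.
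\item[(2)] Suppose that nodes $e,e'$ join $P,Q$ to the points $\zeta=h,h'$ of a third component ${\mathbb P}^1$, with coordinates $\zeta-h$ and $\zeta-h'$. If all variables other than $q_e,q_{e'}$ are set to zero, then
\[
T\equiv-\frac{q_eq_{e'}}{(h-h')^2}\,v(P)\odot v(Q)\pmod{\m^3}.
\]
\end{description}
\end{lemma}

\begin{proof}
(1) Set to zero all variables except $q=q_e$ and the positions of $P$ and $Q$, and normalize the other nodes. We obtain a generically smooth family of compact type, together with constant components. Extend $\omega,\omega'\in K$ to sections of the relative dualizing sheaf. At the node,
\[
\omega=\Bigl(a_0+\sum_{i\ge1}a_ix^i-\sum_{i\ge1}b_iy^i\Bigr)\frac{dx}x,
\]
where, modulo $q$, we have $a_0=0$, $a_1=(\omega/dx)(P)$ and $b_1=(\omega/dy)(Q)$. Expand $\omega'$ likewise.

The Kodaira--Spencer class of $q\,\partial/\partial q$ is represented by the vector field $x\,\partial/\partial x$ on one punctured branch. Its pairing with $\omega\omega'$ is the constant term in $x$ of $\omega\omega'/(dx/x)^2$, after putting $y=q/x$. Up to sign, this is $q(a_1b_1'+a_1'b_1)$ modulo $q^2$. It agrees with the Kodaira--Spencer pairing of the Jacobian where $q\ne0$, and hence identically. Divide by $q$, set $q=0$, and apply Lemma \ref{Lmatrix}(2).

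(2) Write $q=q_e$, $q'=q_{e'}$ and $d=h'-h$. Eliminating $\zeta$ from $x(\zeta-h)=q$ and $y(\zeta-h')=q'$ gives
\[
(x-q/d)(y+q'/d)=-qq'/d^2.
\]
So if we normalize the other nodes and contract the line, we obtain the family in (1), with the points moved to $x=q/d$ and $y=-q'/d$, and with parameter $-qq'/d^2$. The contraction does not change the Jacobian.
\end{proof}

\subsection{A building block of genus seven}

\begin{proposition}\label{Pcheap}
Let $n\ge1$ and $g\ge\max(2,n^2-n+1)$. There is a smooth curve $Y$ of genus $g$ such that $J_Y[p]$ has local-local part $I_1^n$ and $S^2K\to H^0(Y,(\Omega^1)^{\otimes2})$ is injective. Every $\G$ with $r\le n$ occurs in the expected dimension in genus $g$.
\end{proposition}

\begin{proof}
Take $n$ supersingular elliptic curves and join each pair by two nodes. The genus is $n^2-n+1$. If necessary, attach an ordinary curve by one node to reach genus $g$. Call the result $X_0$.

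The linear part of $T_{ii}$ is a parameter for the moduli of the $i$-th elliptic curve. By Lemma \ref{Lnode}(1), the linear part of $T_{ij}$ for $i\ne j$ is $\lambda q_e+\lambda'q_{e'}$, where $e,e'$ are the two nodes joining the $i$-th and $j$-th curves and $\lambda\lambda'\ne0$. So the entries of $T$ define a regular quotient of $R$ of codimension $\binom{n+1}2$, in which no node parameter is zero.

By Lemma \ref{Lmatrix}(1) and Section \ref{Sboundary}, these entries generate the same ideal as the minors of size $g-n+1$ of Frobenius on $H^1(X,\OO)$. So the substack of $\overline{\M}_g$ defined by these minors is smooth of codimension $\binom{n+1}2$ at $X_0$, and is not locally contained in the boundary. Let $Y$ be a nearby smooth curve on it. By semicontinuity, $Y$ has $a$-number $n$ and $p$-rank $g-n$. Smoothness of the substack at $Y$ says that the entries $T_{ij}$, $i\le j$, of the matrix of $Y$ have independent differentials on $\M_g$. By Lemma \ref{Lmatrix}(2), this is the required injectivity.

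In particular, $T$ defines a flat map from the deformation space of $Y$ to $\Sym_n$. The last claim follows from Lemma \ref{Lmatrix}(3), since $Z_n(\G)$ is a non-empty cone of codimension $c$.
\end{proof}

From now on, fix such a curve $Y$ with $n=3$ and genus $7$, and a basis of $K$ as in Lemma \ref{Lmatrix}. Let ${\mathcal N}$ be the irreducible threefold of triples $(P,Q,q)$, where $P,Q\in Y$ and $q$ is a non-zero element of the tensor product of the tangent lines at $P$ and $Q$. The $3\times3$ matrix $q\,v(P)v(Q)^t$ does not depend on the local coordinates.

\begin{lemma}\label{Lthree}
The map $\Psi:{\mathcal N}^3\to\Mat_3$ given by $\sum_{i=1}^3q_i\,v(P_i)v(Q_i)^t$ is dominant.
\end{lemma}

\begin{proof}
Let $C\subset k^3$ be the closure of the set of multiples of the vectors $v(P)$. It is irreducible and lies on no quadric. So it is the cone over an integral plane curve $\varphi=0$ of degree at least $3$. We must show that the sums $\sum_{i=1}^3v_iw_i^t$ with $v_i,w_i\in C$ are dense. This does not depend on the basis of $k^3$. Using a general line, we may assume that $C$ contains $(1,0,0)$, $(0,1,0)$ and $(-1,-1,0)$.

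No $b\ne0$ satisfies $C+b\subset C$. Otherwise $C+kb\subset C$ by homogeneity, and $C$ would contain a plane. So, for general $w\in C$, the condition $w+b\in C$ lowers the dimension of any given positive-dimensional variety of vectors $b$. Choosing three general points in turn, we find independent $w_1^0,w_2^0,w_3^0\in C$ such that only finitely many $b$ satisfy $w_i^0+b\in C$ for all $i$.

Consider the variety of tuples $(\delta,v_1,v_2,v_3,w_1,w_2,w_3)$, with $\delta\in k$, $v_i\in k^3$ and $w_i\in C$, such that
\[
v_{11}=v_{22}=1,\qquad v_{31}=-1,\qquad\varphi(v_{i1},v_{i2},\delta v_{i3})=0\quad(i=1,2,3).
\]
Each of its components has dimension at least $10$. Map it to $k\times\Mat_3$ by $(\delta,\sum v_iw_i^t)$. We claim that the point with $\delta=0$, $v_1=(1,0,0)$, $v_2=(0,1,0)$, $v_3=(-1,-1,0)$ and $w_i=w_i^0$ is isolated in its fibre.

When $\delta=0$, the first two coordinates of each $v_i$ take finitely many values, so they are locally constant. The first two rows of the matrix are then $w_1-w_3$ and $w_2-w_3$. They determine the $w_i$ up to finitely many choices. The third row is $\sum v_{i3}w_i$, and it determines the $v_{i3}$. This proves the claim.

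The map is therefore dominant. So its restriction to some fixed $\delta\ne0$ dominates $\Mat_3$. Multiplying the third row by $\delta$ completes the proof.
\end{proof}

\subsection{Smoothing result}

Let $n=3m$. Divide each $n\times n$ matrix $M$ into $3\times3$ blocks, and let $M_{ij}$ now denote the block in position $(i,j)$. For a set ${\mathcal B}$ of pairs $i<j$, let $L_{\mathcal B}\subset\Sym_n$ be the space of matrices with $M_{ij}=0$ for all pairs $i<j$ outside ${\mathcal B}$.

\begin{proposition}\label{Psmooth}
Let $m\ge3$. Suppose that $L=L_{\mathcal B}$ meets $Z=Z_{3m}(\G)$ transversally at some point $T_0$. Then $\G$ occurs in the expected dimension in every genus $g\ge15m+3\,\#{\mathcal B}-8$.
\end{proposition}

\begin{proof}
\emph{Step 1: a cone of perturbations.}
Choose distinct $h_1,\ldots,h_m\in k$. Choose general points $P_{i\ell}\in Y$, with local coordinates, for $1\le i\le m$ and $1\le\ell\le9$. The matrices $v(P)v(Q)^t$ span $\Mat_3$. So, for each $i\ne j$, the nine matrices $v(P_{i\ell})v(P_{j\ell})^t$ form a basis. For $u=(u_{i\ell})\in k^{9m}$, define $M(u)\in\Sym_n$ by
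\[
M(u)_{ii}=0,\qquad M(u)_{ij}=-\sum_{\ell=1}^9\frac{u_{i\ell}u_{j\ell}}{(h_i-h_j)^2}\,v(P_{i\ell})v(P_{j\ell})^t.
\]
Let $\Gamma$ be the closure of the set of these matrices. It is an irreducible cone.

Let $\Gamma_i$ be the linear space of symmetric matrices supported on the off-diagonal blocks in row $i$ and column $i$. Then $\Gamma_i\subset\Gamma$. To see this, put $u_{i\ell}=\delta^{-1}$ and $u_{j\ell}=\delta x_{j\ell}$ for $j\ne i$, and let $\delta$ tend to $0$.

\smallskip
\emph{Step 2: a solution with general blocks.}
Consider
\[
\Sigma=\{(M,\Lambda)\in\Gamma\times L\mid M+\Lambda\in Z\}.
\]
By transversality, $\Sigma\to\Gamma$ is smooth at $(0,T_0)$. The completed local ring of $\Gamma$ at $0$ is a domain, because its associated graded ring is the coordinate ring of $\Gamma$. The completed local ring of $\Sigma$ at $(0,T_0)$ is a power series ring over it. Hence exactly one component $\Sigma_0$ of $\Sigma$ passes through $(0,T_0)$, and it dominates $\Gamma$.

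For each $i$, the affine space $\{(M,T_0-M)\mid M\in\Gamma_i\cap L\}$ lies in $\Sigma$ and contains $(0,T_0)$. So it lies in $\Sigma_0$. Therefore the map $\Sigma_0\to\Gamma_i\cap L$ which records the off-diagonal blocks of $\Lambda$ in row and column $i$ is surjective.

Since $\Sigma_0$ is irreducible, a general point $(M^0,\Lambda^0)\in\Sigma_0$ has all of the following properties.
\begin{description}
\item[(a)] $M^0=M(u^0)$ for some $u^0$ with no zero coordinate.
\item[(b)] $L$ and the tangent space of $Z$ at $M^0+\Lambda^0$ span $\Sym_n$.
\item[(c)] For each $i$, the tuple of blocks of $\Lambda^0$ indexed by the pairs of ${\mathcal B}$ containing $i$ is general.
\end{description}
By (c), Lemma \ref{Lthree} and generic flatness, for each $(i,j)\in{\mathcal B}$ there is a point $\xi_{ij}\in{\mathcal N}^3$ at which $\Psi$ is flat and $\Psi(\xi_{ij})=\Lambda^0_{ij}$. Take copies $Y_1,\ldots,Y_m$ of $Y$. Regard the three points $P$ of $\xi_{ij}$ as lying on $Y_i$, and the three points $Q$ as lying on $Y_j$.

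The points obtained in this way on $Y_i$ are distinct from each other and from the $P_{i\ell}$. Indeed, suppose that $d$ pairs of ${\mathcal B}$ contain $i$. The tuples with a coincidence form a proper closed subset of $({\mathcal N}^3)^d$. It has dimension less than $9d$, so its image in $(\Mat_3)^d$ is avoided by (c).

\smallskip
\emph{Step 3: the stable curve.}
Let $X_0$ consist of $Y_1,\ldots,Y_m$ and nine copies of ${\mathbb P}^1$, with three kinds of nodes:
\begin{itemize}
\item the \emph{legs}, which join $P_{i\ell}\in Y_i$ to the point $h_i$ of the $\ell$-th line;
\item the \emph{bonds}, three for each $(i,j)\in{\mathcal B}$, which join $Y_i$ to $Y_j$ at the points of $\xi_{ij}$;
\item some \emph{extra} nodes, which join the first two lines.
\end{itemize}
The curve is stable since $m\ge3$. Without the extra nodes, its genus is
\[
7m+(9m+3\,\#{\mathcal B})-(m+9)+1=15m+3\,\#{\mathcal B}-8.
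\]
Add enough extra nodes to make the genus $g$.

Write the deformation ring as $R=k[[z,u,q,t,s]]$. Here $u$, $q$ and $s$ are the parameters of the legs, the bonds and the extra nodes. The variables $z$ move the endpoints of the bonds. The variables $t$ are the remaining moduli of the pointed components, chosen so that the components and the other marked points, with their coordinates, are constant on $t=0$. Give $z,u,q,t,s$ the weights $0,1,2,2,3$. We claim that
\begin{equation}\label{Eleading}
T=M(u)+\Lambda(z,q,t)+(\text{terms of weight at least }3),
\end{equation}
where $\Lambda$ has values in $L$ and is described as follows. Its block $(i,j)\in{\mathcal B}$ is $\Psi$ evaluated on the three corresponding bonds. Its diagonal part is a surjective linear function from the space of $t$ to $(\Sym_3)^m$.

To check the claim, compute each coefficient by setting the other variables of positive weight to zero. If they are all zero, then $A$ is constant and $T=0$. The terms linear in $t$ are given by Lemma \ref{Lmatrix} and Proposition \ref{Pcheap}. The terms linear in $q$ are given by Lemma \ref{Lnode}(1). If only one leg is smoothed, or two legs on different lines, then normalizing the other nodes and contracting these lines gives constant curves, so $T=0$. Two legs on the same line are covered by Lemma \ref{Lnode}(2). This accounts for all monomials of weight at most $2$.

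Let $\Phi=M+\Lambda$, regarded as a map $\Spec k[[z]][u,q,t,s]\to\Sym_n$. Let $x^0$ be a closed point with $z=0$, $u=u^0$, all $s$ equal to $1$, and $q$ given by the $\xi_{ij}$, at which $\Lambda=\Lambda^0$. The map $(u,\Lambda)$ to $k^{9m}\times L$ is flat at $x^0$. By (b), the condition $M(u)+\Lambda\in Z$ has codimension $c$ in $k^{9m}\times L$ at $(u^0,\Lambda^0)$. Thus $\Phi^{-1}(Z)$ has codimension $c$ at $x^0$.

\smallskip
\emph{Step 4: leaving the boundary.}
Let $R_1\subset R[\epsilon^{\pm1}]$ be generated over $R$ by $\epsilon$ and by $u/\epsilon$, $q/\epsilon^2$, $t/\epsilon^2$, $s/\epsilon^3$. Then $R_1[1/\epsilon]=R[\epsilon^{\pm1}]$, and $R_1/(\epsilon)$ is the polynomial ring over $k[[z]]$ in the rescaled variables. Let $R'$ be the local ring of $R_1$ at the point $x^0$ of the divisor $\epsilon=0$. It is regular. By \eqref{Eleading}, the matrix $T'=T/\epsilon^2$ has entries in $R'$ and reduces to $\Phi$ modulo $\epsilon$.

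Let $W\subset\Spec R'$ be the inverse image of $Z$ under $T'$. It contains the closed point, and it is cut out by $c$ equations because $Z$ is smooth. Its intersection with $\epsilon=0$ has codimension $c+1$ by Step 3. Hence each component of $W$ has codimension exactly $c$ and is not contained in $\epsilon=0$.

All the rescaled node parameters are non-zero at $x^0$. So the curves over $\Spec R'[1/\epsilon]$ are smooth, and the map $\Spec R'[1/\epsilon]\to\M_g$ is flat. By Lemma \ref{Lmatrix}(3), Section \ref{Sboundary} and the fact that $Z$ is a cone, the inverse image of $\M_g[\G]$ is $W\cap\{\epsilon\ne0\}$. By flatness, a generic point of this set maps to a generic point of $\M_g[\G]$ with the same codimension $c$.
\end{proof}

\section{Results on Prescribed $p$-Torsion}\label{Sresults}

\subsection{Group schemes of codimension at most $3g-81(g-f)$}

\begin{theorem}\label{Tmain}
Let $p$ be any prime. Let $\G$ be a symmetric ${\rm BT}_1$ group scheme of rank $p^{2r}$ and $p$-rank $0$, with $r\ge1$, whose stratum has codimension $c$. If $c\le3g-81r$, then the locus of smooth curves $X$ of genus $g$ with
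\[
J_X[p]\cong({\mathbb Z}/p\oplus\mu_p)^{g-r}\oplus\G
\]
is non-empty and has a component of dimension $3g-3-c$.
\end{theorem}

\begin{proof}
If $r\le3$, this follows from Proposition \ref{Pcheap}. Suppose that $r\ge4$ and put $m=\lceil2r/3\rceil\ge3$. By Lemma \ref{Lsparse}, some $T_0\in Z_{3m}(\G)$ has at most $5r$ non-zero entries above the diagonal. Permute the coordinates and choose a staircase $S$ as in Lemma \ref{Ltangent}. Let ${\mathcal B}$ be the set of pairs $i<j$ whose block meets $S$ or the support of $T_0$. Then $L_{\mathcal B}$ meets $Z_{3m}(\G)$ transversally at $T_0$.

If the block $(i,j)$ meets $S$ and $2\le i<j$, then the block $(i-1,j-1)$ is contained in $S$. So there are at most $c/9$ such blocks. At most $\lceil r/3\rceil-1$ blocks $(1,j)$ with $j\ge2$ meet $S$. Thus $\#{\mathcal B}\le c/9+r/3+5r$, and
\[
15m+3\,\#{\mathcal B}-8\le(10r+10)+(c/3+16r)-8\le c/3+27r\le g.
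\]
The result follows from Proposition \ref{Psmooth}.
\end{proof}

For most group schemes, $r$ is small compared to $c$.

\begin{corollary}\label{Calmost}
Fix $0<\lambda<3$. Among the Ekedahl--Oort strata of $\A_g$ of codimension at most $\lambda g$, the proportion which meet $\M_g$ in a component of the expected dimension tends to $1$ as $g\to\infty$, uniformly in $p$.
\end{corollary}

\begin{proof}
The strata correspond to the subsets $\{g+1-i\mid\nu_i=\nu_{i-1}\}$ of $\{1,\ldots,g\}$. The sum of the subset is $c$ and its largest element is $r$. Put $\delta=(3-\lambda)/81$. Theorem \ref{Tmain} applies when $c\le\lambda g$ and $1\le r\le\delta g$.

Let $Q(x)$ be the number of sets of positive integers with sum at most $x$. By the Hardy--Ramanujan estimate, $\log Q(x)\sim\pi\sqrt{x/3}$. Deleting the largest element shows that at most $3g\,Q((\lambda-\delta)g)$ sets have sum at most $\lambda g$ and an element greater than $\delta g$. This number is $o(Q(\lambda g))$.
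\end{proof}

\subsection{All group schemes occur when $g-f\le\sqrt{6g}-16$}

\begin{theorem}\label{Tall}
Let $p$ be any prime and suppose that $1\le g-f\le\sqrt{6g}-16$. Each of the $2^{g-f-1}$ symmetric ${\rm BT}_1$ group schemes of rank $p^{2g}$ and $p$-rank $f$ is the $p$-torsion of the Jacobian of a smooth curve of genus $g$, and its locus in $\M_g$ has a component of the expected dimension. The statement about the dimension is false whenever $g-f\ge\sqrt{6g}$.
\end{theorem}

\begin{proof}
Let $r=g-f$. The hypothesis forces $g\ge49$, so Proposition \ref{Pcheap} applies if $r\le6$. Otherwise put $m=\lceil r/3\rceil\ge3$ and let ${\mathcal B}$ consist of all pairs. Then $L_{\mathcal B}=\Sym_{3m}$ is transversal to $Z_{3m}(\G)$, which is non-empty by Lemma \ref{Lsparse}. Also
\[
6\Bigl(15m+3\binom m2-8\Bigr)=9m^2+81m-48<(3m+14)^2\le(r+16)^2\le6g.
\]
So Proposition \ref{Psmooth} applies. If $r\ge\sqrt{6g}$, then $I_1^r$ has $c=r(r+1)/2>3g-3$.
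\end{proof}

\begin{remark}
For small $r$, the bound $g\ge r^2-r+1$ of Proposition \ref{Pcheap} is better. For every $p$, it gives both group schemes of $p$-rank $g-2$ when $g\ge3$, and all four of $p$-rank $g-3$ when $g\ge7$. Compare \cite[Cor.\ 4.5, Prop.\ 4.9]{P}.
\end{remark}

\subsection{Prescribed $p$-rank and $a$-number}

If only the $p$-rank and the $a$-number are prescribed, then $g-f$ can be arbitrarily large.

\begin{lemma}\label{Lchain}
For every $d\ge1$, there is a smooth curve of genus $d$ with $p$-rank $0$ and $a$-number $1$.
\end{lemma}

\begin{proof}
We may assume that $d\ge2$. Let $X/R$ be the universal deformation of a chain of $d$ supersingular elliptic curves, with node parameters $q_1,\ldots,q_{d-1}$. Choose a section through a smooth point of each component. The classes of simple poles along these sections form a basis of $H^1(X,\OO)$. Let $B$ be the matrix of Frobenius in this basis; its entries lie in $\m$.

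Modulo $q_l$, the module $H^1(X,\OO)$ splits compatibly with Frobenius and with the basis. So $q_l$ divides $B_{ij}$ whenever $i\le l<j$. Frobenius acts on $H(T)/E$ by $-T$, so $B$ agrees with $T$ to first order, up to scaling rows and columns. By Lemma \ref{Lnode}(1), $B_{l,l+1}$ is a unit times $q_l$.

Expand the minor with rows $1,\ldots,d-1$ and columns $2,\ldots,d$. Every term is divisible by every $q_l$, because the rows $1,\ldots,l$ cannot all be matched with the columns $2,\ldots,l$. Every term other than $\prod B_{l,l+1}$ contains a factor $B_{ij}$ with $j\ge i+2$, so it lies in $\m^d$. The minor is therefore a unit times $q_1\cdots q_{d-1}$. Hence all smooth fibres have $a$-number at most $1$.

By \cite[Thm.\ 2.3]{FG}, the $p$-rank $0$ locus in $\overline{\M}_d$ has pure dimension $2d-3$, while its boundary has dimension $2d-4$. So some smooth fibre has $p$-rank $0$, and its $a$-number is $1$.
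\end{proof}

\begin{remark}
Every component of the $p$-rank $0$ locus has such a chain in its closure \cite[Cor.\ 3.6]{AP}. So this proof, combined with \cite[Prop.\ 3.7]{P}, also gives the generic $a$-number predicted for $\M_g$ in \cite[Conj.\ 3.6]{P}. We do not need this.
\end{remark}

\begin{theorem}\label{Tfa}
Let $p$ be any prime and suppose that $2\le a\le\min(g-f,\sqrt{6f}-15)$. The locus of smooth curves of genus $g$ with $p$-rank $f$ and $a$-number $a$ has a component of codimension $c=g-f+\binom a2$ in $\M_g$.
\end{theorem}

\begin{proof}
By Theorem \ref{Tall}, there is a curve $X'$ of genus $f$ at which $\M_f[I_1^{a-1}]$ has codimension $\binom a2$. Let $X''$ be a curve of genus $d=g-f-a+1$ as in Lemma \ref{Lchain}. Join $X'$ to $X''$ by $a$ nodes at general points. The result has genus $g$, $p$-rank $f$ and $a$-number $a$. In its deformation space, let $W$ be the closed set where the $p$-rank and $a$-number of $A$ are the same as those of $A_0$.

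Near $A_0$, the corresponding locus of abelian varieties is the closure of a single stratum of codimension $c$ \cite[Prop.\ 11.1]{O}, \cite[Rem.\ 4.4]{D}. So every component of $W$ has codimension at most $c$. By the choice of $X'$ and \cite[Thm.\ 2.3]{FG}, the set $W\cap\{q_1=\cdots=q_a=0\}$ has codimension $a+\binom a2+d=c+1$.

The $a\times a$ matrix $T$ vanishes on $W$. By Lemmas \ref{Lmatrix} and \ref{Lnode}(1), the first $a-1$ entries of its last column form a vector $\sum q_ev_e$, where $v_e\in R^{a-1}$ and any $a-1$ of the $v_e$ form a basis. So if one $q_e$ vanishes at a point of $W$, then all of them do. Thus $W\cap\{q_e=0\}$ has codimension $c+1$ for each $e$. It follows that every component of $W$ has codimension $c$ and that its generic curve is smooth.
\end{proof}

\section{Questions and related results}\label{Squest}

\subsection{Limitations of the method}

The stable curves in Proposition \ref{Psmooth} have about $c/3$ loops or more in their dual graphs, and each loop contributes to the $p$-rank. So the method cannot reach curves of small $p$-rank. In particular, we have not answered the following question.

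\begin{question}
Let $\lambda<3$ and let $g$ be large. Does \emph{every} stratum of codimension at most $\lambda g$ meet $\M_g$ in a component of the expected dimension, for every $p$?
\end{question}

By Theorem \ref{Tmain}, only the strata with $g-f>(3-\lambda)g/81$ remain. Our theorems also produce just one component of the expected dimension, and they do not bound the dimensions of the other components. We have not optimized the constants $81$ and $16$.

\subsection{The case $p=2$}

In characteristic $2$, the exact forms on a curve are the forms $h^2dx$, and the $a$-number is the number of independent sections of a theta characteristic \cite{SV}. This has two consequences for our results.

First, Clifford's theorem gives $a\le(g+1)/2$. For example, $I_1^4$ does not occur in genus $6$, although $c=10$ and $3g-3=15$. So the hypothesis of Theorem \ref{Tmain} cannot be replaced by $c\le3g-3$ for all $g$ and $p$.

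Second, the product of two exact regular forms $h_1^2dx$ and $h_2^2dx$ is the square of the regular form $h_1h_2\,dx$. These products therefore span a space of dimension at most $g$. By Lemma \ref{Lmatrix}(2), the Torelli map is nowhere transversal to the stratum of $I_1^r$ once $\binom{r+1}2>g$. So the expected dimension in Theorem \ref{Tall} cannot be strengthened to transversality for all $p$.

\end{document}
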